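\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bv}{\mathbf{v}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\ee}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Value}{\mathsf{Value}}
\newcommand{\Prob}{\mathsf{Prob}}
\newcommand{\Loss}{\mathsf{Loss}}
\newcommand{\Inf}{\mathrm{Inf}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{The approximation curve of MAX 2-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brakensiek, Huang and Zwick gave a computer-assisted proof of Austrin's
\emph{Simplicity Conjecture}, and concluded that $\beta\approx0.94016567$ is the
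optimal approximation ratio for MAX 2-SAT under the \emph{Unique Games Conjecture}
(UGC). This ratio describes one point of the tradeoff between the optimum of an
instance and the value that can be found efficiently. We determine the whole
tradeoff. For every $c\in(\frac12,1)$ we give an explicit $s(c)$ such that, on
instances of optimum at least $c$, the value $s(c)$ can be approached in polynomial
time and, under UGC, cannot be exceeded by any constant. The optimal algorithms use
one Gaussian vector and a clipped linear threshold function. In particular,
$s(1-\eps)=1-(K+o(1))\sqrt\eps$ for an explicit $K\approx0.5077$.

The main step is to show that simple configurations are the worst 2-clause
configurations that matter for \emph{every} slope of the threshold function. The
proof is analytic, so it also removes the computer from the proof of Austrin's
conjecture. The same argument proves the version of the conjecture that was needed
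to show that the algorithms of Raghavendra and Tan are optimal for MAX $k$-VC and
for MAX 2-SAT and MAX CUT with a cardinality constraint.
\end{abstract}

\section{Introduction}

Since the work of Goemans and Williamson \cite{GW95}, the best approximation
algorithms for Boolean constraint satisfaction problems have been obtained by
rounding semidefinite programs (SDPs). For MAX CUT, their ratio
$\alpha_{GW}\approx0.87856$ is optimal under Khot's Unique Games Conjecture
\cite{Khot02,KKMO07,MOO10}. O'Donnell and Wu \cite{OW08} later answered a finer
question. For every $c$, they found the largest cut that can be guaranteed in
polynomial time in a graph whose maximum cut contains a fraction $c$ of the edges.
The resulting function of $c$ is the \emph{approximation curve} of the problem.

Less is known about MAX 2-SAT. Lewin, Livnat and Zwick (LLZ) \cite{LLZ02} designed
an algorithm whose ratio they estimated to be $0.940$. Austrin \cite{Aus07} proved
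UG-hardness at $\beta\approx0.94016567$, the ratio of the optimally tuned LLZ
algorithm on a one-parameter family of \emph{simple} configurations of SDP vectors,
and conjectured that no configuration is worse. Brakensiek, Huang and Zwick
\cite{BHZ24} proved this using interval arithmetic. The hard instances in this
result have optimum about $0.949$. For instances of optimum $1-\eps$, Charikar,
Makarychev and Makarychev \cite{CMM09} achieve $1-O(\sqrt\eps)$, which matches the
hardness result of \cite{KKMO07} up to the constant in the $O(\cdot)$.

In this paper we find the approximation curve of MAX 2-SAT. As in \cite{BHZ24},
clauses have one or two literals, and their weights sum to $1$.

\subsection{Our results}

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function,
and let $T(x)=\Phi^{-1}(\frac{1+x}2)$. For $0<h<1$ and $0\le x<1$, put
\begin{equation}\label{eq:Gamma}
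\Gamma_h(x)=\frac1\pi\int_0^{\sqrt h}
\frac{\ee^{-T(x)^2(1+v^{-2})/2}}{1+v^2}\,dv .
\end{equation}
For $\lambda\ge0$, define
\[
\delta(\lambda)=\sup_{0<h<1,\ \lambda h<1}\Gamma_h(\lambda h),\qquad
\psi(\lambda)=\max\Big\{\delta(\lambda),\frac{1-\lambda}2\Big\},
\]
and let
\begin{equation}\label{eq:s}
s(c)=1-\inf_{\lambda\ge0}\big\{\lambda(1-c)+\psi(\lambda)\big\}.
\end{equation}

\begin{theorem}[Main]\label{thm:curve}
Let $\frac12<c<1$ and $\eta>0$.
\begin{enumerate}
\item[(a)] There is a randomized polynomial time algorithm that, given a MAX 2-SAT
instance of optimum at least $c$, finds an assignment of expected value at least
$s(c)-\eta$.
\item[(b)] Under UGC, it is NP-hard to distinguish instances of optimum at least $c$
from instances of optimum at most $s(c)+\eta$.
\end{enumerate}
\end{theorem}

The algorithm is threshold rounding with the function
\[
f_\lambda(b)=\max\{-1,\min\{1,\lambda b\}\},
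\]
where the slope $\lambda$ is chosen according to \eqref{eq:s}. For $\lambda\le1$
this is the LLZ algorithm with parameter $\lambda$. Its analysis rests on the next
theorem. Here $\Value(\theta)$ is the SDP value of a clause with configuration
$\theta$, and $\Prob_\lambda(\theta)$ is the probability that the rounding satisfies
the clause (see Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:simple}
For every $\lambda\ge0$ and every feasible configuration $\theta$,
\[
1-\Prob_\lambda(\theta)\ \le\ \lambda\,(1-\Value(\theta))+\psi(\lambda).
\]
The constant $\psi(\lambda)$ is best possible, already for simple configurations
and unit clauses.
\end{theorem}

Austrin's constant is defined by the equation $\delta(\beta)=1-\beta$. For
$\lambda=\beta$, Theorem~\ref{thm:simple} thus reads
$\Prob_\beta(\theta)\ge\beta\cdot\Value(\theta)$, which is the main theorem of
\cite{BHZ24}. Letting $\lambda\to\infty$ gives the sharp form of the bound of
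\cite{CMM09}.

\begin{corollary}\label{cor:sqrt}
Let $\kappa=\frac2\pi\max_{y\ge0}y\,(\varphi(y)-y\Phi(-y))\approx0.06444$ and
$K=2\sqrt\kappa\approx0.5077$. Then $s(1-\eps)\ge1-K\sqrt\eps$ for
$0<\eps\le\kappa$, and $s(1-\eps)=1-(K+o(1))\sqrt\eps$ as $\eps\to0$.
\end{corollary}

For comparison, the instances of \cite{KKMO07} give hardness with the constant
$\sqrt2/\pi\approx0.450$.

Our last result concerns problems in which a prescribed constant fraction
$q\in(0,1)$ of the variables must be true. MAX $k$-VC is the case of MAX 2-SAT with
such a constraint in which no literal is negated.

\begin{theorem}\label{thm:card}
Let $\gamma=\sup_{0<d<1}\Gamma_d(d)/(1-d)\approx0.071$. The worst ratio of the
rounding with $f_1$ is $1-\gamma$ on clauses and $1-2\gamma$ on cut constraints, and
in both cases it equals the worst ratio on simple configurations. Consequently,
under UGC and for the worst $q$, the approximability threshold is exactly
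$1-\gamma\approx0.929$ for MAX $k$-VC and for MAX 2-SAT with a cardinality
constraint, and exactly $1-2\gamma\approx0.858$ for MAX CUT with a cardinality
constraint.
\end{theorem}

The algorithms here are due to Raghavendra and Tan \cite{RT12} and the hardness
results to Austrin and Stankovi\'c \cite{AS19}, who observed that the constants
agree numerically. Our contribution is the proof that they are equal.

A proof of UGC was recently announced by OpenAI \cite{Ope26}. Given that result, all
the hardness statements above are plain NP-hardness results. We do not rely on it,
and we indicate where UGC is used.

\subsection{Significance of the results}

Theorem~\ref{thm:curve} shows that the simplicity of the optimal algorithm for MAX
2-SAT is not special to the worst value of $c$. One Gaussian vector and one real
parameter suffice at every point of the curve. For orientation, a rough numerical
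evaluation suggests that the graph of $s$ leaves $(\frac12,\frac12)$ as a segment of
slope about $0.873$, starts to bend at $c\approx0.94$, and touches the line
$s=\beta c$ at $c\approx0.949$. No proof below uses these estimates.

The results also address two questions from the concluding section of \cite{BHZ24}:
whether parts of the computation there can be replaced by analysis, and whether the
simplicity conjecture for cardinality constraints holds.

\subsection{Techniques}

With a linear threshold function, the linear terms of a clause cancel in
$\Prob_\lambda-\lambda\cdot\Value$. This fact is already used in
\cite{Aus07,BHZ24}. What remains is a function $F$ of three variables. We follow
\cite{BHZ24} in studying a global extremum of $F$, and in moving the two biases
toward each other while keeping their sum fixed. In \cite{BHZ24} this move is
analyzed in a small neighborhood, to which the extremum has been confined by
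computer. We analyze it on the whole domain.

For $\lambda\ge1$, the relevant partial derivatives of $F$ have constant sign. For
$\lambda<1$ this is false, and we do not try to locate the exceptional points.
Instead, we show that the first-order conditions at such a point give a lower bound
on a bivariate normal density. Integrating this bound over the correlation shows
that the point cannot be a global maximum. The only numerical input is the
evaluation of a few elementary constants.

\subsection{Comparison to the works of Raghavendra, Austrin, and O'Donnell and Wu}

Raghavendra \cite{Rag08} proved that, under UGC, the approximation curve of any
constraint satisfaction problem is the integrality gap curve of its canonical SDP.
His theorem does not give a formula for the curve, and the number of Gaussian
vectors in his rounding grows with the desired accuracy.

The reduction in our hardness proof is Austrin's \cite{Aus07}. We use it with all
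values of its two parameters and add unit clauses. The new content of
Theorem~\ref{thm:curve} is that these instances are the hardest for every $c$. The
idea of obtaining a whole curve by convex duality between rounding functions and
hard distributions comes from O'Donnell and Wu \cite{OW08}.

\subsection{Other Related Work}

Thresholds that grow like $b/\sqrt\eps$ appear in \cite{CMM09}. Linear threshold
functions were analyzed for bisection problems, with computer assistance, by
Austrin, Benabbas and Georgiou \cite{ABG16}. Ghoshal, Huang, Lee, Makarychev and
Makarychev \cite{GHLMM26} and Ghosh \cite{Gho26} improve on the ratio $\beta$ for
instances of bounded degree. For longer clauses, Brakensiek, Huang, Potechin and
Zwick \cite{BHPZ26} show that, under UGC, the ratio $\frac78$ is not achievable for
MAX SAT.

\subsection*{Organization}

Section~\ref{sec:prelim} fixes notation and collects facts about normal variables.
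Theorem~\ref{thm:simple} is proved in Section~\ref{sec:simple},
Theorem~\ref{thm:curve} and Corollary~\ref{cor:sqrt} in Section~\ref{sec:curve}, and
Theorem~\ref{thm:card} in Section~\ref{sec:card}. Section~\ref{sec:concl} lists some
open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{The SDP relaxation and its configurations}

We encode false as $1$ and true as $-1$. The canonical SDP relaxation has a unit
vector $\bv_0$, which stands for false, and a unit vector $\bv_i$ for each variable.
A negated variable is represented by $-\bv_i$. The \emph{configuration} of a
2-clause whose literals have vectors $\bv,\bv'$ is
\[
\theta=(b_1,b_2,b_{12})=(\bv_0\cdot\bv,\ \bv_0\cdot\bv',\ \bv\cdot\bv').
\]
The SDP imposes the triangle inequalities
\begin{equation}\label{eq:triangle}
-1+|b_1+b_2|\ \le\ b_{12}\ \le\ 1-|b_1-b_2| ,
\end{equation}
and a triple that satisfies them is \emph{feasible}. The value of the clause is
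$\Value(\theta)=(3-b_1-b_2-b_{12})/4$. A unit clause has a configuration $(b)$ with
$b=\bv_0\cdot\bv\in[-1,1]$, and its value is $(1-b)/2$. We treat a clause that
repeats a literal as a unit clause, and we ignore tautologies. The SDP maximizes the
weighted sum of the values.

\begin{definition}
For a feasible triple, let $\omega=\sqrt{(1-b_1^2)(1-b_2^2)}$. Its \emph{relative
pairwise bias} is $\rho=(b_{12}-b_1b_2)/\omega\in[-1,1]$ if $\omega>0$, and $\rho=0$
otherwise. The triple is \emph{simple} if it equals $(b,b,-1+2|b|)$ for some $b$.
\end{definition}

If $\rho\le0$, the right inequality in \eqref{eq:triangle} holds automatically,
since $b_1b_2\le1-|b_1-b_2|$. If $\omega>0$ and $b_1+b_2\ge0$, the left inequality
says that $-\rho\,\omega\le(1-b_1)(1-b_2)$, that is,
\begin{equation}\label{eq:Delta}
-\rho\le\ee^{-\Delta},\qquad\text{where }\Delta=\artanh b_1+\artanh b_2\ge0 .
\end{equation}
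We will also use the identity $\cosh\Delta=(1+b_1b_2)/\omega$.

\subsection{Normal random variables}

Let $\varphi_\rho$ and $\Phi_\rho$ be the joint density and distribution function of
two standard normal variables with correlation $\rho$. We use the standard formulas
(see, e.g., \cite{BHZ24})
\begin{equation}\label{eq:partials}
\frac{\partial\Phi_\rho(t_1,t_2)}{\partial t_1}
=\varphi(t_1)\,\Phi\Big(\frac{t_2-\rho t_1}{\sqrt{1-\rho^2}}\Big),\qquad
\frac{\partial\Phi_\rho(t_1,t_2)}{\partial\rho}=\varphi_\rho(t_1,t_2).
\end{equation}
The function $T$ is odd, and it is increasing and convex on $[0,1)$. Put
\[
I(x)=\frac1{T'(x)}=\sqrt{2/\pi}\;\ee^{-T(x)^2/2},\qquad
Q(x)=\frac{T(x)}x,\qquad Q(0)=\sqrt{\pi/2}.
\]
By convexity, $Q$ is an increasing function of $|x|$.

The substitution $\rho=(v^2-1)/(v^2+1)$ gives
\begin{equation}\label{eq:subst}
\varphi_\rho(t,t)\,d\rho=\frac1\pi\cdot\frac{\ee^{-t^2(1+v^{-2})/2}}{1+v^2}\,dv .
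\end{equation}
Since $\Phi_{-1}(-t,-t)=0$ for $t\ge0$, integrating from $\rho=-1$ shows that
\begin{equation}\label{eq:Gamma2}
\Gamma_h(x)=\Phi_{\rho_h}(-T(x),-T(x)),\qquad\text{where }\rho_h=-\frac{1-h}{1+h}.
\end{equation}
We use \eqref{eq:Gamma2} to define $\Gamma_h$ on all of $[-1,1]$. By
\eqref{eq:partials},
\begin{equation}\label{eq:Gammaprime}
\Gamma_h'(x)=-\Phi\big(-T(x)/\sqrt h\big),
\end{equation}
so $\Gamma_h$ is decreasing and convex.

\begin{proposition}\label{prop:oneD}
For $|x|<1$ we have
\[
\text{(a) }\ I(x)\ge\sqrt{2/\pi}\,(1-x^2),\qquad
\text{(b) }\ I(x)^2<1-x^2,\qquad
\text{(c) }\ I(x)<Q(x)(1-x^2).
\]
\end{proposition}

\begin{proof}
Let $t=T(x)$. Then $1-x^2=4(\Phi_1(t,t)-\Phi_0(t,t))$. Using \eqref{eq:subst} and
replacing $v$ by $1/v$, we get the classical formula (cf.\ \cite{Owen56})
\[
1-x^2=\frac4\pi\int_0^1\frac{\ee^{-t^2(1+v^2)/2}}{1+v^2}\,dv .
\]
The numerator lies between $\ee^{-t^2}$ and $\ee^{-t^2/2}$, so $1-x^2$ does as well.
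This gives (a) and (b). For (c), bound the denominator by $2$:
\[
1-x^2>\frac2\pi\,\ee^{-t^2/2}\int_0^1\ee^{-t^2v^2/2}\,dv=\frac{I(x)}{Q(x)} .\qedhere
\]
\end{proof}

\subsection{Threshold rounding}

Let $\bv_i^\perp$ be the unit vector in the direction of the component of $\bv_i$
orthogonal to $\bv_0$. If this component is zero, use a new direction orthogonal to
all other vectors. The rounding with slope $\lambda$ draws a standard Gaussian
vector $\bg$, and sets the $i$-th variable to false if and only if
\[
\bv_i^\perp\cdot\bg<T\big(f_\lambda(\bv_0\cdot\bv_i)\big).
\]
This is a member of the family ${\cal THRESH}^-$ of \cite{LLZ02}. As $f_\lambda$ is
odd, the same rule almost surely describes the negated literals. Hence the values
$X_1,X_2\in\{-1,1\}$ of the literals of a 2-clause satisfy
$\Exp X_i=f_\lambda(b_i)$, and they are obtained by thresholding two standard normal
variables with correlation $\rho$.

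\subsection{Unique Games and Majority is Stablest}

We use UGC in its standard regular bipartite form \cite{Khot02,KR08}. An instance
consists of a regular bipartite graph $(U,V,E)$ and a permutation $\pi_{uv}$ of
$[R]$ for each edge. A labeling $\ell$ satisfies the edge $uv$ if
$\ell(v)=\pi_{uv}(\ell(u))$. UGC states that for every $\xi>0$ there is an $R$ for
which it is NP-hard to tell whether some labeling satisfies a $1-\xi$ fraction of
the edges, or no labeling satisfies more than a $\xi$ fraction.

For $0<h<1$, let $\mu_h$ be the distribution on $\{0,1\}^2$ with $\mu_h(0,0)=h$ and
$\mu_h(0,1)=\mu_h(1,0)=\frac{1-h}2$. Its two coordinates have correlation $\rho_h$.
For $g:\{0,1\}^R\to[0,1]$, let
$\Inf_i^{\le k}(g)=\sum_{S\ni i,\,|S|\le k}\hat g(S)^2$, where the Fourier expansion
is with respect to the $\frac{1-h}2$-biased measure. This is a convex function of
$g$, and $\sum_i\Inf_i^{\le k}(g)\le k$. We need the following form of the Majority
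is Stablest theorem.

\begin{theorem}[\cite{MOO10,Mos10}; see also \cite{Aus07}]\label{thm:MIS}
For all $0<h<1$ and $\eta>0$ there are $k$ and $\zeta>0$ such that the following
holds for every $R$. If $g:\{0,1\}^R\to[0,1]$ has $\Inf_i^{\le k}(g)\le\zeta$ for
all $i$, then
\[
\mathop{\Exp}_{(a,a')\sim\mu_h^{\otimes R}}[g(a)g(a')]\ \ge\ \Gamma_h(1-2\Exp g)-\eta .
\]
\end{theorem}

\section{The worst configurations are simple for every slope}\label{sec:simple}

In this section we prove Theorem~\ref{thm:simple}. For $\lambda=0$ every literal is
false with probability $\frac12$ and the inequality is trivial, so fix $\lambda>0$.
Let
\[
\Loss(\theta)=1-\Prob_\lambda(\theta)-\lambda(1-\Value(\theta)).
\]
We must show that $\Loss(\theta)\le\psi(\lambda)$. For a 2-clause with
$\lambda|b_1|,\lambda|b_2|\le1$, put $x_i=\lambda b_i$. The clause is violated with
probability $(1+x_1+x_2+\Exp[X_1X_2])/4$, and therefore
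\begin{equation}\label{eq:F}
4\,\Loss(\theta)=1-\lambda+F(\theta),\qquad\text{where }
F(\theta)=\Exp[X_1X_2]-\lambda b_{12}.
\end{equation}
The function $F$ is unchanged if we swap $b_1$ and $b_2$, or negate both. The
configuration $(-h,-h,-1+2h)$ has value $1$ and relative pairwise bias $\rho_h$.
Hence, by \eqref{eq:Gamma2},
\begin{equation}\label{eq:simpleloss}
\Loss(\pm h,\pm h,-1+2h)=\Gamma_h(\lambda h)\qquad(0<h<1,\ \lambda h<1).
\end{equation}

Call a feasible triple \emph{regular} if $\lambda|b_1|,\lambda|b_2|<1$ and
$-1<\rho<0$. The proof has three steps.
\begin{enumerate}
\item Unit clauses and non-regular triples have loss at most
$\max\{0,\frac{1-\lambda}2\}$.
\item On regular triples we compute the derivatives of $F$. For $\lambda\ge1$ they
always point toward a simple configuration.
\item For $\lambda<1$, the value of $F$ is small at any non-simple regular triple
that could be a maximum.
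\end{enumerate}

\subsection{Step 1}

\begin{lemma}\label{lem:nonregular}
If $\theta$ is a unit clause configuration or a non-regular feasible triple, then
$\Loss(\theta)\le\max\{0,\frac{1-\lambda}2\}$. Equivalently,
$F(\theta)\le|1-\lambda|$ whenever $F(\theta)$ is defined.
\end{lemma}

\begin{proof}
The loss of a unit clause is $\frac{1+f_\lambda(b)}2-\lambda\frac{1+b}2$. This equals
$\frac{1-\lambda}2$ if $\lambda|b|\le1$, and is at most $0$ otherwise. Now let
$\theta$ be a triple.

\emph{Case 1: $\lambda|b_i|\ge1$ for some $i$}, say $i=1$. If $\lambda b_1\le-1$, the
clause is always satisfied and the loss is at most $0$. If $\lambda b_1\ge1$, the
clause is violated with probability $\frac{1+f_\lambda(b_2)}2$. By
\eqref{eq:triangle} we have $1-\Value(\theta)\ge\max\{0,\frac{b_1+b_2}2\}$. So
$\lambda(1-\Value(\theta))\ge\max\{0,\frac{1+\lambda b_2}2\}$, and again the loss is
at most $0$. In the remaining cases we assume $|x_1|,|x_2|<1$.

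\emph{Case 2: $\rho=-1$.} By symmetry, assume $b_1+b_2\ge0$. Then \eqref{eq:Delta}
forces $b_2=-b_1$. Thus $b_{12}=-1$ and $X_2=-X_1$, and the loss is $0$.

\emph{Case 3: $\rho\ge0$.} Let $\omega'=\sqrt{(1-x_1^2)(1-x_2^2)}$. The Hermite
expansion and the Cauchy--Schwarz inequality give
$\mathrm{Cov}(X_1,X_2)\le\rho\,\omega'$ (Gebelein's inequality). Hence
\begin{equation}\label{eq:geb}
F\le(x_1x_2+\rho\,\omega')-\lambda(b_1b_2+\rho\,\omega)
=\lambda(\lambda-1)b_1b_2+\rho\,(\omega'-\lambda\omega).
\end{equation}
The first term on the right is at most $|1-\lambda|$, because $\lambda|b_1b_2|\le1$.
This settles the case $\rho=0$. It also settles the case $\lambda\ge1$, in which
$\omega'\le\omega$.

Suppose that $\lambda<1$ and $\rho>0$, and assume $b_1\ge b_2$. Define
\[
S(b_1,b_2)=\exp\Big(-\int_{b_2}^{b_1}\frac{db}{1-b^2}\Big).
\]
Then $b_1b_2+S(b_1,b_2)\,\omega=1-b_1+b_2$, so \eqref{eq:triangle} gives
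$\rho\le S(b_1,b_2)$. Moreover $S(b_1,b_2)\le S(x_1,x_2)$, because
$\frac\lambda{1-\lambda^2b^2}\le\frac1{1-b^2}$. Since $\omega'\ge\omega$, the bound
\eqref{eq:geb} increases with $\rho$. We conclude that
\begin{align*}
F&\le\big(x_1x_2+S(x_1,x_2)\,\omega'\big)-\lambda\big(b_1b_2+S(b_1,b_2)\,\omega\big)\\
&=(1-x_1+x_2)-\lambda(1-b_1+b_2)=1-\lambda.\qedhere
\end{align*}
\end{proof}

\subsection{Step 2}

Consider a regular triple. By the symmetries of $F$ we may assume that
\[
b_1=h+m,\qquad b_2=h-m,\qquad h,m\ge0 .
\]
We regard $F$ as a function of $(h,m,b_{12})$. Write
\[
r=-\rho\in(0,1),\qquad \tau=\sqrt{\frac{1-r}{1+r}},\qquad
T(x_1)=B+A,\qquad T(x_2)=B-A .
\]
Since $x_1\ge|x_2|$, both $A$ and $B$ are nonnegative. For $0\le u<1$, let
\begin{equation}\label{eq:p}
p(u)=4\varphi_{-u}(B+A,B-A)
=\frac2{\pi\sqrt{1-u^2}}\exp\Big(-\frac{A^2}{1+u}-\frac{B^2}{1-u}\Big).
\end{equation}

\begin{proposition}\label{prop:derivs}
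Let $J=\int_{-\tau A}^{\tau A}\varphi(B/\tau+y)\,dy$. Then
\begin{align}
F&=-\lambda(1-\lambda)b_1b_2+\int_0^r\big(\lambda\omega-p(u)\big)\,du,\label{eq:Fint}\\
\frac{\partial F}{\partial b_{12}}&=\frac{p(r)}\omega-\lambda,\label{eq:Fb}\\
\frac{\partial F}{\partial m}&=-2\lambda J+\frac{2m}\omega(1-r\cosh\Delta)\,p(r).\label{eq:Fm}
\end{align}
If $m=0$, then
\begin{equation}\label{eq:Fh}
\frac{\partial F}{\partial h}\ \ge\ \frac{2h}{\tau\omega}\,
\ee^{-rB^2/(1-r)}\big(\lambda^2\omega-I(\lambda h)^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $C(x_1,x_2,\rho)=\Exp[X_1X_2]=4\Phi_\rho(T(x_1),T(x_2))-1-x_1-x_2$. By
\eqref{eq:partials},
\[
\frac{\partial C}{\partial\rho}=p(-\rho),\qquad
\frac{\partial C}{\partial x_1}=2\Phi\Big(\frac B\tau-\tau A\Big)-1,\qquad
\frac{\partial C}{\partial x_2}=2\Phi\Big(\frac B\tau+\tau A\Big)-1 .
\]
Together with $C(x_1,x_2,0)=x_1x_2$ and $b_{12}=b_1b_2-r\omega$, the first formula
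gives \eqref{eq:Fint} and \eqref{eq:Fb}. For fixed $b_{12}$ we have
$\partial\rho/\partial b_1=-b_2/\omega+\rho b_1/(1-b_1^2)$, and symmetrically for
$b_2$. Therefore
\[
\frac{\partial\rho}{\partial m}
=\frac{b_1-b_2}\omega+\rho\,\frac{(b_1-b_2)(1+b_1b_2)}{\omega^2}
=\frac{2m}\omega(1-r\cosh\Delta),
\]
and the chain rule gives \eqref{eq:Fm}.

If $m=0$, then $A=0$, $\omega=1-h^2$ and
$\partial\rho/\partial h=-2h(1+r)/\omega$. Thus
\[
\frac{\partial F}{\partial h}=2\lambda\big(2\Phi(B/\tau)-1\big)-\frac{2h}\omega(1+r)p(r).
\]
By \eqref{eq:p}, $(1+r)p(r)=\tau^{-1}I(\lambda h)^2\ee^{-rB^2/(1-r)}$. Since
$(\tau^{-2}-1)/2=r/(1-r)$ and $\int_{-B}^B\varphi=\lambda h$, we also have
\[
2\Phi(B/\tau)-1=\frac1\tau\int_{-B}^B\varphi(y)\,\ee^{-ry^2/(1-r)}\,dy
\ \ge\ \frac{\lambda h}\tau\,\ee^{-rB^2/(1-r)} .
\]
This proves \eqref{eq:Fh}.
\end{proof}

\begin{lemma}\label{lem:large}
Let $\lambda\ge1$, and consider a regular triple. If $m>0$, then
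$\partial F/\partial m<0$. If $m=0$, then $\lambda^2\omega>I(\lambda h)^2$, and so
$\partial F/\partial h>0$ when $h>0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:omega}
\lambda^2\omega=\sqrt{(\lambda^2-x_1^2)(\lambda^2-x_2^2)}\ge\sqrt{(1-x_1^2)(1-x_2^2)} .
\end{equation}
The second claim follows from this, Proposition~\ref{prop:oneD}(b) and
\eqref{eq:Fh}.

Let $m>0$, and put $G=\exp(-B^2/(2\tau^2)-\tau^2A^2/2)$. From the inequality
$\varphi(z+y)+\varphi(z-y)\ge2\varphi(z)\ee^{-y^2/2}$ we get
$J\ge\sqrt{2/\pi}\;\tau AG$. Since $\frac1{1+r}=\frac{1+\tau^2}2$ and
$\frac1{1-r}=\frac{1+\tau^{-2}}2$, equation \eqref{eq:p} gives
\[
(1-r)p(r)=\frac{2\tau}\pi\,\ee^{-(A^2+B^2)/2}\,G=\sqrt{2/\pi}\;\tau G\sqrt{I(x_1)I(x_2)} .
\]
We substitute these into \eqref{eq:Fm} and use $\cosh\Delta\ge1$. It then suffices
to prove that
\begin{equation}\label{eq:need}
\lambda^2\omega\cdot\frac A{\lambda m}>\sqrt{I(x_1)I(x_2)} .
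\end{equation}
Let $Q_i=Q(x_i)$. As $x_1\ge|x_2|$, we have $Q_1\ge Q_2$ and
\[
\frac A{\lambda m}=\frac{Q_1x_1-Q_2x_2}{x_1-x_2}
=\frac{Q_1+Q_2}2+\frac{(Q_1-Q_2)(x_1+x_2)}{2(x_1-x_2)}\ge\sqrt{Q_1Q_2}.
\]
Now \eqref{eq:need} follows from \eqref{eq:omega} and
Proposition~\ref{prop:oneD}(c).
\end{proof}

\subsection{Step 3}

Throughout this step, $0<\lambda<1$ and the triple is regular. We keep the notation
of Step~2, and put $W=\lambda^2\omega$. We say that $F$ is \emph{small} at the triple
if
\[
F\le1-\lambda\qquad\text{or}\qquad F<\frac\lambda{\sqrt2}-\frac12 .
\]
The second bound is the value of $F$ at the feasible triple $(0,0,-1/\sqrt2)$, where
$\Exp[X_1X_2]=\frac2\pi\arcsin(-1/\sqrt2)=-\frac12$. It exceeds $0.122$ when
$\lambda\ge0.88$.

\begin{proposition}\label{prop:B}
We have
$\displaystyle B^2\le\frac{\pi\lambda^2}4(\cosh\Delta-1)\le\frac{\pi\lambda^2(1-r)^2}{8r}$.
\end{proposition}

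\begin{proof}
The derivative of $y\mapsto T(\lambda\tanh y)$ is $\lambda(1-b^2)/I(\lambda b)$,
where $b=\tanh y$. By Proposition~\ref{prop:oneD}(a), this is at most
$\lambda\sqrt{\pi/2}$. Hence
$2B=T(\lambda b_1)-T(-\lambda b_2)\le\lambda\sqrt{\pi/2}\,\Delta$. The first
inequality follows since $\Delta^2\le2(\cosh\Delta-1)$. The second holds since
$\cosh\Delta\le(r+1/r)/2$ by \eqref{eq:Delta}.
\end{proof}

\begin{lemma}\label{lem:asym}
If $m>0$, $\partial F/\partial m=0$ and $\partial F/\partial b_{12}\le0$, then $F$ is
small.
\end{lemma}

\begin{proof}
We first bound $p(r)$ from below. Expanding the squares gives
\[
\varphi(B/\tau+\tau y)=\varphi(B+y)\exp\Big(-\frac{rB^2}{1-r}+\frac{ry^2}{1+r}\Big).
\]
Also, $\int_{-A}^A\varphi(B+y)\,dy=(x_1-x_2)/2=\lambda m$. Therefore
\[
J=\tau\int_{-A}^A\varphi(B/\tau+\tau y)\,dy\ \ge\ \lambda m\tau\,\ee^{-rB^2/(1-r)} .
\]
By Proposition~\ref{prop:B} we have $B^2\le\cosh\Delta-1$, so
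\[
1-r\cosh\Delta\ \le\ 1-r-rB^2\ \le\ (1-r)\,\ee^{-rB^2/(1-r)} .
\]
When we insert these two bounds into \eqref{eq:Fm}, the exponential factors out, and
$\partial F/\partial m=0$ yields $\lambda^2\tau\le(1-r)p(r)/\omega$. That is,
\begin{equation}\label{eq:key}
\sqrt{1-r^2}\;p(r)\ge W .
\end{equation}
On the other hand, $p(r)\le\lambda\omega$ by \eqref{eq:Fb}. Comparing the two bounds,
we obtain
\begin{equation}\label{eq:r}
r^2\le1-\lambda^2 .
\end{equation}

Next we extend \eqref{eq:key} to all $u\in[0,r]$. Let $L=\ln\frac2{\pi W}$. By
\eqref{eq:p} and \eqref{eq:key}, we have $A^2\le(1+r)L$. For $0\le u\le r$ it follows
that
\[
\sqrt{1-u^2}\;p(u)\ \ge\ \sqrt{1-r^2}\;p(r)\exp\Big(-\frac{A^2(r-u)}{(1+u)(1+r)}\Big)
\ \ge\ W\ee^{-L(r-u)} .
\]
Since $(1-u^2)^{-1/2}\ge\ee^{u^2/2}$, this gives
$p(u)\ge W\big(1+u^2/2-L(r-u)\big)$. We put this into \eqref{eq:Fint}, and use
$|b_1b_2|\le1-\omega$ (Cauchy--Schwarz) and $\lambda\omega-W=\lambda(1-\lambda)\omega$.
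The result is
\[
F\le\lambda(1-\lambda)-\lambda(1-\lambda)\omega(1-r)-\frac{Wr^3}6+\frac{WLr^2}2 .
\]
By \eqref{eq:r}, we have $\lambda(1-\lambda)\omega\ge W(1-\lambda)\ge Wr^2/2$. Hence
\[
F\le\lambda(1-\lambda)+\frac{r^2}2\,W\Big(\ln\frac2{\pi W}-1+\frac{2r}3\Big).
\]
For any real $z$, the maximum of $W(\ln\frac2{\pi W}-z)$ over $W>0$ is
$\frac2\pi\ee^{-1-z}$. Using \eqref{eq:r} once more, we arrive at
\begin{equation}\label{eq:final}
F\le(1-\lambda)\Big(\lambda+(1+\lambda)\frac{\ee^{-2+2r/3}}\pi\Big).
\end{equation}

If $\lambda\le\frac56$, we use $\ee^{-4/3}/\pi<0.084<\frac1{11}$ and
$\lambda+\frac{1+\lambda}{11}\le1$ to get $F\le1-\lambda$.

If $\lambda>\frac56$, then $r<\sqrt{11}/6$ by \eqref{eq:r}, and
$\ee^{-2+2r/3}/\pi<0.0623<\frac1{16}$. Thus
$F\le(1-\lambda)(\lambda+\frac{1+\lambda}{16})$. For $\lambda\le0.88$ the second
factor is at most $0.9975$, so $F\le1-\lambda$. For $\lambda\ge0.88$ the product is
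decreasing in $\lambda$, so $F<0.12<\lambda/\sqrt2-\frac12$.
\end{proof}

\begin{lemma}\label{lem:sym}
If $m=0$ and $W\le I(\lambda h)^2$, then $F$ is small.
\end{lemma}

\begin{proof}
Here $A=0$, so for $0\le u\le r$ equation \eqref{eq:p} gives
\[
p(u)\ge I(\lambda h)^2\,\ee^{-uB^2/(1-u)}\ge W\Big(1-\frac{uB^2}{1-r}\Big).
\]
We have $b_1b_2=h^2\ge0$ and $\omega\le1$. So by \eqref{eq:Fint} and
Proposition~\ref{prop:B},
\[
F\le\lambda(1-\lambda)r+\frac{\lambda^2r^2B^2}{2(1-r)}
\le r\cdot\lambda(1-\lambda)+(1-r)\cdot\frac{\pi\lambda^4}{16}
\le\max\Big\{\lambda(1-\lambda),\frac{\pi\lambda^4}{16}\Big\}.
\]
If the first term is the larger one, then $F\le1-\lambda$. For $\lambda\le0.88$, the
second term is less than $0.118<1-\lambda$. On $[0.88,1]$, the convex function
$\pi\lambda^4/16$ lies strictly below the linear function $\lambda/\sqrt2-\frac12$,
because it does so at both endpoints: $0.118<0.122$ and $0.197<0.207$.
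\end{proof}

\subsection{Wrapping-Up}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The constant cannot be improved, by \eqref{eq:simpleloss} and because the unit
configuration $(0)$ has loss $\frac{1-\lambda}2$. By Lemma~\ref{lem:nonregular}, it
remains to bound the loss of regular triples.

Let $\cal D$ be the compact set of points $(b_1,b_2,\rho)$ such that
\[
|b_1|,|b_2|\le\min\{1,1/\lambda\},\qquad -1\le\rho\le0,\qquad
b_1b_2+\rho\,\omega\ge-1+|b_1+b_2| .
\]
It contains all regular triples. The function
$F=C(\lambda b_1,\lambda b_2,\rho)-\lambda(b_1b_2+\rho\,\omega)$ is continuous on
$\cal D$, so it attains its maximum $F^*$. If $F^*\le|1-\lambda|$, we are done by
\eqref{eq:F}. Assume that $F^*>|1-\lambda|$.

At a point with $\omega=0$, replacing $\rho$ by $0$ does not decrease $F$. So
Lemma~\ref{lem:nonregular} shows that every maximizer is a regular triple. Take one
with $h,m\ge0$. If $\lambda<1$, then $F$ is not small there, because $F^*>1-\lambda$
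and $F^*\ge\lambda/\sqrt2-\frac12$.

Near this triple, the only constraint is $b_{12}\ge-1+2|h|$. We can therefore move
$m$ in both directions and increase $b_{12}$, which shows that
$\partial F/\partial m=0$ and $\partial F/\partial b_{12}\le0$. If $m>0$, this
contradicts Lemma~\ref{lem:large} when $\lambda\ge1$, and Lemma~\ref{lem:asym} when
$\lambda<1$. Hence $m=0$.

We next have $\lambda^2\omega>I(\lambda h)^2$. This follows from
Lemma~\ref{lem:large} when $\lambda\ge1$, and from Lemma~\ref{lem:sym} when
$\lambda<1$. The strict inequality persists if $h$ is increased slightly, and by
\eqref{eq:Fh} such an increase makes $F$ strictly larger, even if we start from
$h=0$. So $h$ cannot be increased, which means that $b_{12}=-1+2h$.

The maximizer is thus simple, and regularity gives $0<h<1$ and $\lambda h<1$. By
\eqref{eq:simpleloss}, its loss is at most $\delta(\lambda)$.
\end{proof}

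\section{The approximation curve}\label{sec:curve}

As is customary, we ignore the errors caused by approximating real parameters by
rationals. They can be absorbed into $\eta$.

\subsection{The Rounding Scheme}

\begin{proof}[Proof of Theorem~\ref{thm:curve}(a)]
Choose $\lambda\ge0$ with $\lambda(1-c)+\psi(\lambda)\le1-s(c)+\eta/2$. Find a
feasible SDP solution of value at least $c-\eta/(2\lambda+2)$, and round it with
$f_\lambda$. Summing Theorem~\ref{thm:simple} over the clauses shows that the
expected weight of the violated clauses is at most
$\lambda(1-c)+\eta/2+\psi(\lambda)\le1-s(c)+\eta$.
\end{proof}

\subsection{Matching Hardness}

Call a pair $(\eps,\nu)$ \emph{realizable} if for every $\eta>0$ there is a
polynomial time map from 3-SAT formulas to MAX 2-SAT instances that sends
satisfiable formulas to instances of optimum at least $1-\eps-\eta$, and
unsatisfiable formulas to instances of optimum at most $1-\nu+\eta$. The set of
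realizable pairs is closed. It is also convex, since we can take weighted disjoint
unions of instances produced from the same formula.

The next proposition is Austrin's reduction \cite{Aus07} in the form that we need.
We include the proof for completeness.

\begin{proposition}\label{prop:hard}
Assume UGC. For $0<h<1$ and $0\le w\le1$, the pair $(wh,\nu)$ is realizable, where
$\nu=\min_{x\in[-1,1]}\{\Gamma_h(x)+wx\}$.
\end{proposition}

\begin{proof}
Given $\eta$, take $k$ and $\zeta$ from Theorem~\ref{thm:MIS}, and start from a
Unique Games instance with $\xi<\min\{\eta,\eta\zeta^2/(4k)\}$. Create a variable
$z_{v,a}$ for every $v\in V$ and $a\in\{0,1\}^R$. For an edge $uv$, let $a^{uv}$ be
the string whose coordinate $\pi_{uv}(i)$ is $a_i$. The weight of a clause is its
probability in the following experiment. Choose $u\in U$, two independent neighbors
$v,v'$ of $u$, and $(a,a')\sim\mu_h^{\otimes R}$. Let $z=z_{v,a^{uv}}$ and
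$z'=z_{v',(a')^{uv'}}$. Output $z\lor z'$ with probability $1-w$, and
$\bar z\lor\bar z'$ with probability $w$.

Suppose that a labeling $\ell$ satisfies a $1-\xi$ fraction of the edges. Set
$z_{v,a}$ to false if and only if $a_{\ell(v)}=1$. If $uv$ and $uv'$ are both
satisfied, then $z\lor z'$ is never violated, and $\bar z\lor\bar z'$ is violated
with probability $h$. So the violated weight is at most $wh+2\eta$.

Suppose now that no labeling satisfies more than a $\xi$ fraction of the edges, and
fix an assignment. Let $g_v(a)\in\{0,1\}$ indicate that $z_{v,a}$ is false, and let
$g_u(a)$ be the average of $g_v(a^{uv})$ over the neighbors $v$ of $u$. Given $u$,
the clause is violated with probability
\[
(1-w)\,\Exp[g_u(a)g_u(a')]+w\,\Exp[(1-g_u(a))(1-g_u(a'))]
=\Exp[g_u(a)g_u(a')]+w(1-2\Exp g_u).
\]
By Theorem~\ref{thm:MIS}, this is at least $\nu-\eta$ unless
$\Inf^{\le k}_i(g_u)>\zeta$ for some $i$. In the latter case, label $u$ with $i$. By
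convexity, at least a $\zeta/2$ fraction of the neighbors $v$ of $u$ then have
$\Inf^{\le k}_{\pi_{uv}(i)}(g_v)\ge\zeta/2$. Each $g_v$ has at most $2k/\zeta$
coordinates of such influence, and we label $v$ with a random one of them. In
expectation, this satisfies at least a $\zeta^2/(4k)$ fraction of the edges at $u$.
By the choice of $\xi$, at most an $\eta$ fraction of the vertices $u$ are of this
kind. So the violated weight is at least $\nu-2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}(b)]
For $\lambda\ge0$ and $0<h<1$ with $\lambda h<1$, let
$w=-\Gamma_h'(\lambda h)$. By \eqref{eq:Gammaprime}, we have $0<w\le\frac12$. Since
$\Gamma_h$ is convex, $\Gamma_h(x)+wx$ is minimized at $x=\lambda h$.
Proposition~\ref{prop:hard} therefore shows that
\[
P_{\lambda,h}=\big(wh,\ \Gamma_h(\lambda h)+\lambda wh\big)
\]
is realizable. Its second coordinate is at most $\Gamma_h(0)\le\frac14$. The pairs
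$(0,0)$ and $(\frac12,\frac12)$ are realized by the fixed instances $\{z\}$ and
$\{z,\bar z\}$. Let ${\cal H}\subseteq[0,\frac12]^2$ be the closed convex hull of
all these pairs. Every point of $\cal H$ is realizable.

The function $N(\eps)=\max\{\nu:(\eps,\nu)\in{\cal H}\}$ is concave on
$[0,\frac12]$, and it attains its maximum at $\frac12$, so it is nondecreasing. Let
$\eps=1-c\in(0,\frac12)$, and let $\lambda\ge0$ be the slope of a supporting line of
$N$ at $\eps$. Then
\[
N(\eps)-\lambda\eps\ \ge\ \nu'-\lambda\eps'\qquad\text{for all }(\eps',\nu')\in{\cal H}.
\]
At $(\frac12,\frac12)$ the right side is $\frac{1-\lambda}2$, and at $P_{\lambda,h}$
it is $\Gamma_h(\lambda h)$. Hence $N(\eps)\ge\lambda\eps+\psi(\lambda)\ge1-s(c)$.

Thus $(1-c,1-s(c))$ is realizable for every $c\in(\frac12,1)$. The function $s$ is a
supremum of affine functions, so it is convex and hence continuous on this interval.
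Applying what we have proved to a slightly larger value of $c$ gives the theorem.
\end{proof}

\subsection{Almost satisfiable instances}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
Let $y=\lambda\sqrt{\pi h/2}$. In \eqref{eq:Gamma}, use
$T(\lambda h)\ge\sqrt{\pi/2}\,\lambda h$, drop the factor
$\ee^{-T(\lambda h)^2/2}/(1+v^2)\le1$, and rescale $v$ by $\sqrt h$. This gives
\[
\Gamma_h(\lambda h)\le\frac{\sqrt h}\pi\int_0^1\ee^{-y^2/(2v^2)}\,dv
=\frac2{\pi\lambda}\,y\big(\varphi(y)-y\Phi(-y)\big),
\]
where the last step is an integration by parts. Hence
$\delta(\lambda)\le\kappa/\lambda$. If $y>0$ is fixed and $\lambda\to\infty$, then
$h\to0$ and $\lambda h\to0$, and the ratio of the two sides tends to $1$ by dominated
convergence. So $\lambda\delta(\lambda)\to\kappa$.

For $\eps\le\kappa$, taking $\lambda=\sqrt{\kappa/\eps}\ge1$ in \eqref{eq:s} gives
$1-s(1-\eps)\le2\sqrt{\kappa\eps}$. Conversely, given $0<\kappa'<\kappa$, choose
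$\Lambda$ such that $\delta(\lambda)\ge\kappa'/\lambda$ for $\lambda\ge\Lambda$. For
such $\lambda$ we have $\lambda\eps+\psi(\lambda)\ge2\sqrt{\kappa'\eps}$. For
$\lambda<\Lambda$ we have $\psi(\lambda)\ge\delta(\Lambda)>0$, as $\delta$ is
nonincreasing, and this exceeds $2\sqrt{\kappa'\eps}$ once $\eps$ is small.
\end{proof}

\section{Cardinality constraints}\label{sec:card}

A cut constraint with configuration $(b_1,b_2,b_{12})$ has SDP value
$(1-b_{12})/2$, and is satisfied when $X_1\ne X_2$. Let $\alpha_{\rm sat}$ and
$\alpha_{\rm cut}$ be the infima, over all feasible configurations of positive
value, of the probability that the rounding with $f_1$ satisfies a clause or a cut
constraint, respectively, divided by its SDP value. We use two known results. In
both, $\eta>0$ is arbitrary.
\begin{itemize}
\item (\cite{RT12}; see \cite[Section 4]{AS19}.) For every fixed $q\in(0,1)$, MAX
2-SAT and MAX CUT with cardinality $qn$ can be approximated in polynomial time
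within $\alpha_{\rm sat}-\eta$ and $\alpha_{\rm cut}-\eta$, respectively.
\item (\cite[Section 3]{AS19}, in our notation.) For $0<d<1$ and $q=\frac{1-d}2$, it
is UG-hard to approximate MAX $k$-VC within $1-\frac{\Gamma_d(d)}{1-d}+\eta$, and
MAX CUT with cardinality $qn$ within $1-\frac{2\Gamma_d(d)}{1-d}+\eta$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:card}]
By these results, it is enough to show that $\alpha_{\rm sat}=1-\gamma$ and
$\alpha_{\rm cut}=1-2\gamma$. Let $\lambda=1$. Unit clauses have ratio $1$. Given a
feasible triple, put $d=(1+b_{12})/2$. We claim that
\begin{equation}\label{eq:cardF}
F\le4\gamma(1-d).
\end{equation}

For a non-regular triple, $F\le0$ by Lemma~\ref{lem:nonregular}. For a regular
triple, we have $0<d<1$, and we may assume that $m\ge0$ and $0\le h\le d$. Keeping
$b_{12}$ fixed, first decrease $m$ to $0$ and then increase $h$ to $d$. Along this
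path the biases stay in $(-1,1)$, and $b_{12}\ge-1+2h$ continues to hold. The product
$b_1b_2=h^2-m^2$ increases, so $\rho$ stays negative. Also $\rho>-1$, since otherwise
we would have $b_{12}=-1$, as in Case~2 of Lemma~\ref{lem:nonregular}. So all triples
on the path are regular, and by Lemma~\ref{lem:large}, $F$ does not decrease. The
path ends at $(d,d,-1+2d)$, where $F=4\Gamma_d(d)$ by \eqref{eq:simpleloss}. This
proves \eqref{eq:cardF}.

By \eqref{eq:F}, a clause is satisfied with probability $\Value-F/4$, and
$\Value\ge1-d$ by \eqref{eq:triangle}. A cut constraint has value $1-d$ and is
satisfied with probability $1-d-F/2$. So \eqref{eq:cardF} gives
$\alpha_{\rm sat}\ge1-\gamma$ and $\alpha_{\rm cut}\ge1-2\gamma$. On the simple
configuration $(d,d,-1+2d)$, the two ratios are $1-\frac{\Gamma_d(d)}{1-d}$ and
$1-\frac{2\Gamma_d(d)}{1-d}$. Hence both inequalities are equalities.
\end{proof}

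\section{Concluding remarks and open problems}\label{sec:concl}

We have shown that the family of clipped linear threshold functions and Austrin's
family of hard instances, together with unit clauses, match along the entire
approximation curve of MAX 2-SAT. Several related curves remain unknown.

The low end of our curve relies on unit clauses. If every clause must have two
distinct variables, a random assignment already achieves $\frac34$, and the curve
must be different for small $c$. We expect that rounding functions like those of
\cite{OW08} are needed there.

Two restrictions of MAX 2-SAT are studied in \cite{BHZ24}: Horn clauses, and
2-clauses without negations. Their optimal ratios are known, but we have not
determined their curves. The optimal threshold functions for these problems are not
odd, so a version of Theorem~\ref{thm:simple} for clipped affine functions would be
a natural first step. Such a version might also help to find the optimal ratio under
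a cardinality constraint for each individual $q$, which Theorem~\ref{thm:card} does
not do.

\end{document}
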